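# A polynomial bound for the Picard number of Kähler–Einstein Fano manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a complex Fano manifold of dimension $n\ge2$. Casagrande's paper [C13] is part of a programme to bound the Picard number $\rho(X)$. The expected bound is $\rho\le 9n/2$ [C22, Remark 9]. The best results I know of are the following.

* One has $\rho\le10$ for $n=3$ (Mori–Mukai) and $\rho\le18$ for $n=4$ [C24]. Fano fourfolds with $\rho>9$ are products of surfaces [C25].
* Toric Fano manifolds have $\rho\le2n$ [C06].
* The generalized Mukai inequality $\rho(\iota-1)\le n$, where $\iota$ is the pseudoindex, is proved in [OAI]. It gives no bound when $\iota=1$.
* In general, bounds on $\rho$ come from bounds on $(-K_X)^n$. The bound of Kollár–Miyaoka–Mori [KMM] is doubly exponential in $n$. For Kähler–Einstein manifolds, Fujita's bound $(-K_X)^n\le(n+1)^n$ [Fu] gives $\rho\le n^{O(n)}$.

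Let $\alpha(X)$ be Tian's invariant, the infimum of $\operatorname{lct}(X,D)$ over effective $\mathbb Q$-divisors $D\equiv-K_X$.

**Theorem 1.** *There is an absolute constant $C$ such that every Fano manifold of dimension $n$ satisfies*
$$\rho(X)\le\bigl(n+1/\alpha(X)\bigr)^C .$$
*Consequently, after enlarging $C$:*

*(a) if $X$ is Kähler–Einstein, or just K-semistable, then $\rho(X)\le n^C$;*

*(b) every Fano manifold satisfies $\rho(X)\le n^{Cn}$.*

Part (a) follows because K-semistability implies $\alpha\ge1/(n+1)$ [FO]. Part (b) follows from Theorem 3, which we deduce from a sharp form of rational chain connectedness.

**Theorem 2.** *Let $Y_1,\dots,Y_k$ be irreducible closed subvarieties of a Fano manifold $X$, with no common point. Then some connected curve with rational components and anticanonical degree at most $\sum\operatorname{codim}Y_i$ meets all of them. In particular, any two points are joined by a chain of rational curves of total anticanonical degree at most $2n$.*

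**Theorem 3.** *Every Fano manifold satisfies $\alpha(X)\ge n^{-6n}$ and $(-K_X)^n\le n^{6n^2+n}$.*

The bound $2n$ is attained by quadrics and by $(\mathbb P^1)^n$. The corresponding bound in [KMM] is exponential. The degree bound in Theorem 3 is optimal up to a factor $O(\log n)$ in the exponent (Remark 4.1).

I do not prove the conjectured linear bound, nor a polynomial bound independent of $\alpha$. The constant $C$ is effective but large. Ampleness is essential in Theorem 1: the permutohedral variety has $-K$ nef and big, $\alpha=1/2$, and $\rho=2^{n+1}-n-2$.

**Method.** Everything starts from a dimension count for limits of based rational curves (§3). This is a form of Mori's bend-and-break, carried out in a space of quasi-maps of the kind introduced by Drinfeld; see [JLR] for other sharp forms of bend-and-break.

Applied at singular points of the Cox ring, the count gives a local analogue of the Mukai inequality (§6). We deduce that reduced divisors of small degree have few components, and then that a slice of the effective cone is nearly centrally symmetric (§7). This slice also has few facets in a suitable sense (§5), and its faces are close to being simplices. A Gaussian argument in the spirit of Figiel–Lindenstrauss–Milman [FLM] shows that such a polytope has small dimension (§8).

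## 2. Notation and quoted results

Put $H=-K_X$. For an effective $\mathbb Q$-divisor $D$, put $\operatorname{Arn}(D)=1/\operatorname{lct}(X,D)$. Let $\operatorname{Eff}$ and $\operatorname{Mov}$ be the cones of effective and of movable divisors in $N^1(X)$. Define
$$\Pi=\{\gamma\in N_1(X): H\cdot\gamma=1,\ D\cdot\gamma\ge0\ \text{for all }D\in \operatorname{Eff}\},$$
$$\mu(D)=\max_{\gamma\in\Pi}D\cdot\gamma=\min\{s: sH-D\in\operatorname{Eff}\}.$$

We use the following results.

**(Q1)** The Cox ring of $X$ is a finitely generated UFD [BCHM], and $\hat X=\operatorname{Spec}\operatorname{Cox}(X)$ is klt [GOST]. In particular $\Pi$ is a rational polytope. The torus $T=\operatorname{Hom}(\operatorname{Pic}X,\mathbb G_m)$ acts on $\hat X$. An open subset $\hat X^\circ$, whose complement has codimension at least $2$, is a $T$-torsor over $X$. We write $s_D$ for the equation of an effective divisor $D$.

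For each vertex of $\Pi$ there is a Mori program $X\dashrightarrow X'$ ending with an elementary contraction of fibre type, such that the transform of a general curve in a general fibre is proportional to that vertex ([Ar], [C13, §2.1]).

**(Q2)** Given finite jets at finitely many points of $\mathbb P^1$ and an integer $c$, there is a map $f:\mathbb P^1\to X$ with these jets and with $H^1(f^*T_X(-c))=0$ ([KMM], [Ko, IV.3], [HT]).

**(Q3)** Every klt Fano variety has a free rational curve in its smooth locus [FRC, Theorem 1.1]. A general deformation of such a curve avoids any given closed subset of codimension at least $2$, and sends a given point of $\mathbb P^1$ to a general point [Ko, II.3].

**(Q4)** Let a torus $T_0$ act on an affine klt variety $V$, fixing a closed point $y$. There is a $T_0$-invariant divisorial valuation $v$ centred at $y$, a Kollár component, such that
$$\mathcal V=\operatorname{Spec}\bigoplus_{j\in\mathbb Z}\{\varphi\in\mathcal O(V):v(\varphi)\ge j\}\,z^{-j}$$
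is of finite type and $V_0=\operatorname{Spec}\operatorname{gr}_v\mathcal O(V)$ is klt ([Xu], [LX]). The map $z:\mathcal V\to\mathbb A^1$ is flat, its central fibre is $V_0$, and $\mathcal V\setminus V_0=V\times\mathbb G_m$.

**(Q5)** The system $|bH|$ is free for $b\ge n(n+1)/2$ and separates points for $b\ge n(n+3)/2$ [AS].

The recent preprint [FRC] is used only for Theorem 1. We also use standard facts on multiplier ideals [La] and Okounkov bodies [LM].

## 3. Limits of based rational curves

Fix a reduced divisor $\Sigma$, possibly empty, and then a very general point $x\in X$. Embed $X$ by a very ample multiple $m_0H$, with $x=[1:0:\dots:0]$.

A *based map* is a morphism $f:\mathbb P^1\to X$ with $f(\infty)=x$. Let $M_d$ be the space of based maps of $H$-degree $d$. Each component has dimension at least $\chi(f^*T_X(-1))=d$.

A point of $M_d$ is a unique tuple of coprime polynomials in $t$, the first monic of degree $m_0d$ and the others of lower degree. Let $Z_d$ be the closure of $M_d$ in the affine space of all tuples satisfying these degree conditions. The action $f(t)\mapsto f(t/\lambda)$ contracts $Z_d$ to the point $o=(t^{m_0d},0,\dots,0)$ as $\lambda\to0$.

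Dividing $P\in Z_d$ by the gcd of its entries gives a based map $g$, the *main component* of $P$.

A *degeneration* is a morphism from a smooth pointed curve $(B,0)$ to $Z_d$ that sends $B\setminus0$ into $M_d$. We write it as $f_\varepsilon$, where $\varepsilon$ is a local parameter. Resolve the induced rational map by blowing up points over $\varepsilon=0$:
$$\mathbb P^1\times B\xleftarrow{\ \beta\ }\mathcal S\xrightarrow{\ F\ }X .$$
Let $\Psi$ and $\Phi$ be the parts of $\beta^*\{\varepsilon=0\}$ and $\beta^*\{t=0\}$, respectively, supported on $\beta^{-1}(0,0)$. Define curve classes
$$\sigma=F_*\Psi,\qquad w=F_*\Phi .$$

For an effective divisor $R$ with $x\notin R$, let $p_R(t,\varepsilon)$ be the monic polynomial in $t$ with divisor $f_\varepsilon^*R$. It extends over $\varepsilon=0$, and its divisor is $\beta_*F^*R$. The projection formula for local intersection numbers at $(0,0)$ gives
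$$\operatorname{ord}_{t=0}p_R(t,0)=R\cdot\sigma+\operatorname{ord}_{t=0}g^*R,\tag{1}$$
$$\operatorname{ord}_{\varepsilon=0}p_R(0,\varepsilon)=R\cdot w+\operatorname{ord}_{\varepsilon=0}(f_\varepsilon(0))^*R.\tag{2}$$
Both sides of (2) are infinite if the arc $f_\varepsilon(0)$ lies in $R$.

Apply (1) to a general hyperplane section, at every point of $\mathbb A^1$. This shows that the gcd of the limit $P$ is $h^{m_0}$ for a monic polynomial $h$, and that
$$e(P):=\operatorname{ord}_0h=H\cdot\sigma .$$
Every curve has $H$-degree at least $1$, and $\Psi$ contains every curve over $(0,0)$. Therefore
$$w\text{ is a combination of at most }e(P)\text{ rational curves, each of degree at most }e(P).\tag{3}$$

Take a log resolution $\tilde X\to X$ of $\Sigma$ that is an isomorphism outside $\Sigma$. Let $E_i$ be the components of the preimage of $\Sigma$, with log discrepancies $A_i\ge1$ over $X$. Lift $g$ to $\tilde g$ and put
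$$\ell(P)=\sum_iA_i\operatorname{ord}_0\tilde g^*E_i .$$
For every effective $\mathbb Q$-divisor $N$ supported on $\Sigma$,
$$\operatorname{ord}_0g^*N\le\operatorname{Arn}(N)\,\ell(P).\tag{4}$$

**Lemma 3.1.** *Every nonempty constructible subset of $Z_d$ of dimension at least $d-c$ contains a point with $e+\ell\le c$.*

*Proof.* Fix $d'$ and integers $m_i\ge0$, and put $\ell=\sum A_im_i$. Let $M$ be a component of the space of maps $\tilde g:\mathbb P^1\to\tilde X$ of $H$-degree $d'$ with $\tilde g(\infty)\notin\bigcup E_i$ and $\operatorname{ord}_0\tilde g^*E_i=m_i$.

Its tangent space lies in $H^0(\mathcal E)$, where $\mathcal E\subset\tilde g^*T_{\tilde X}$ has colength $\sum m_i$. We have
$$\deg\mathcal E\le d'-\sum(A_i-1)m_i-\sum m_i=d'-\ell .$$
If evaluation at $\infty$ is dominant on $M$, then at a general point of $M$ the bundle $\mathcal E$ is generically generated by sections, hence nef. In that case $\dim M\le d'-\ell+n$.

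There are countably many such $M$, and $x$ is very general. So main components with these data vary in dimension at most $d'-\ell$. The polynomial $h$ is monic of degree $d-d'$ and divisible by $t^e$, so it has $d-d'-e$ parameters. The locus in $Z_d$ with given $e$ and $\ell$ therefore has dimension at most $d-e-\ell$. ∎

## 4. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Take $\Sigma=\emptyset$ and put $c=\sum\operatorname{codim}Y_i$. By (Q2), there are $d$ and distinct $a_i\in\mathbb A^1$ for which
$$\{(f,s)\in M_d\times\mathbb G_m: f(sa_i)\in Y_i\text{ for all }i\}$$
is nonempty. Let $W\subset Z_d\times\mathbb A^1$ be the closure of one of its components. Since $X$ is smooth, $\dim W\ge d+1-c$.

The variety $W$ is stable under $(f(t),s)\mapsto(f(t/\lambda),\lambda s)$, so it contains $(o,0)$. Hence $W\cap\{s=0\}$ is nonempty, of dimension at least $d-c$. By Lemma 3.1 it contains a point with $e\le c$.

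Approach this point by a curve in the chosen component. The sections $t=s(\varepsilon)a_i$ all pass through $(0,0)$, and $F$ maps their strict transforms into the respective $Y_i$. So the connected set $F(\beta^{-1}(0,0))$ meets every $Y_i$. It is a union of rational curves of total degree at most $e$. ∎

*Proof of Theorem 3.* Let $D\equiv H$ be an effective $\mathbb Q$-divisor. Put $a(y)=\max\{1,1/\operatorname{lct}_y(D)\}$ and $q=n^2(n+1)/2$. We claim that if $y$ and $y'$ lie on an irreducible curve $\Gamma$, then
$$a(y')\le(1+q\,H\cdot\Gamma)\,a(y).$$

Take a rational number $0<\lambda<1/a(y)$. By Nadel vanishing, Castelnuovo–Mumford regularity and (Q5), the sheaf $\mathcal J(\lambda D)\otimes\mathcal O(qH)$ is globally generated. The ideal is trivial at $y$, so it has a section whose divisor $G\in|qH|$ misses $y$. Thus $\operatorname{mult}_{y'}G\le q\,H\cdot\Gamma$.

Let $E$ be a divisor over $X$ whose centre contains $y'$, with log discrepancy $A_E$. Then
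$$\lambda\operatorname{ord}_ED-A_E<\operatorname{ord}_EG\le A_E\operatorname{mult}_{y'}G .$$
Letting $\lambda\to1/a(y)$ proves the claim.

By Theorem 2, every point is joined to a point outside $\operatorname{Supp}D$ by a chain of degree at most $2n$. Hence $a(y)\le(1+q)^{2n}\le n^{6n}$ for all $y$, which bounds $\alpha$.

For every $s<(H^n)^{1/n}$, some effective $D\equiv H$ has multiplicity at least $s$ at a point. It follows that
$$H^n\le(n/\alpha(X))^n,\tag{5}$$
which gives the degree bound. ∎

**Remark 4.1.** For $n=2k$, consider the polytope
$$x_i,y_i\ge-1,\qquad x_i+y_i\le1+2x_{i-1}\qquad(1\le i\le k,\ x_0=0).$$
It defines a toric Fano tower of $\mathbb P^2$-bundles. Imposing $x_i\ge(3/2)^{i-1}$ shows that it contains a product of triangles whose sides grow like $(3/2)^i$. So $(-K)^n\ge2^{cn^2}$ for some $c>0$ and all large even $n$.

## 5. The vertices of $\Pi$

Put $\Lambda=n+1/\alpha(X)$. We write $u\lesssim u'$ if $u\le\Lambda^Cu'$ for an absolute constant $C$. Call a curve class *short* if it is the class of a rational curve of $H$-degree at most $n+1$.

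**Lemma 5.1.** *(a) For an effective $\mathbb Q$-divisor $D$, both $\operatorname{Arn}(D)$ and the coefficients of $D$ are at most $\Lambda\mu(D)$. Moreover $D\cdot\Gamma\lesssim\mu(D)\,H\cdot\Gamma$ for every curve $\Gamma$.*

*(b) The logarithm of the number of short classes is $\lesssim1$.*

*Proof.* (a) Choose an effective $D'$ with $D+D'\equiv\mu(D)H$. Then $\operatorname{Arn}(D+D')\le\Lambda\mu(D)$, which gives the first assertion. Kawamata's length bound for extremal rays, applied to $(X,\lambda D')$ with $\lambda<1/\operatorname{Arn}(D')$, shows that $D'+2n\operatorname{Arn}(D')H$ is nef. This gives the second.

(b) Put $b=n(n+3)/2$. By (Q5) and a general projection, $|bH|$ gives a homeomorphism of $X$ onto a subvariety of $\mathbb P^{2n+1}$ of degree $\delta=b^nH^n$. By (5), $\log\delta\lesssim1$. The image is cut out set-theoretically by forms of degree $\delta$.

Maps from $\mathbb P^1$ to the image, of a given degree at most $b(n+1)$, are therefore parametrized by an open subset of an affine algebraic set defined by equations of degree $\delta$ in $N\lesssim1$ variables. By Bézout it has at most $\delta^N$ components. The homology class is constant on each. ∎

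**Proposition 5.2.** *Let $\gamma$ be a vertex of $\Pi$.*

*(a) The class $\gamma$ lies in the span of at most $n+1$ short classes.*

*(b) If $D$ is a reduced divisor, the number of its components $E$ with $E\cdot\gamma>0$ is $\lesssim\mu(D)$.*

*Proof.* Choose prime divisors $R_i$ spanning $\gamma^\perp$, and let $\Sigma$ contain them and $D$.

Take the Mori program in (Q1). The variety $X'$ is $\mathbb Q$-factorial and of Fano type, so a general fibre is a klt Fano variety. By (Q3), this fibre contains a free rational curve inside the open set where $X'\dashrightarrow X$ is an open immersion. Thus some free rational curve on $X$ has class proportional to $\gamma$. Deform it to a based map $f\in M_d$, and put $y=f(0)$. This curve misses every $R_i$.

Let $W\subset Z_d$ be the closure of a component through $f$ of $\{f'\in M_d:f'(0)=y\}$. It has dimension at least $d-n$ and contains $o$. Let $G$ be a hyperplane section missing $x$ and $y$. The regular function $p_G(0)$ on $W$ vanishes at $o$. By Lemma 3.1 it vanishes at a point with $e+\ell\le n+1$. Take a degeneration to that point inside the chosen component.

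We have $p_{R_i}=1$. So (2) gives $R_i\cdot w=0$ and $G\cdot w>0$, and $w$ is a positive multiple of $\gamma$. Now (3) proves (a).

If $E\subset D$ and $E\cdot\gamma>0$, then $p_E(0,0)=0$ by (2). By (1) and (4), the number of such $E$ is at most $D\cdot\sigma+\operatorname{Arn}(D)\ell$. Lemma 5.1 gives (b). ∎

Let $\mathcal U$ be the set of subspaces of $N_1(X)$ spanned by at most $n(n+1)$ short classes. We have shown that
$$\log|\mathcal U|\lesssim1,\quad\text{and any }n\text{ vertices of }\Pi\text{ lie in some }U\in\mathcal U.\tag{6}$$

## 6. A local bound on the Cox ring

**Proposition 6.1.** *Let $\hat y\in\hat X$. Let $R$ and $N$ be effective $\mathbb Q$-divisors with $R\equiv H+N$, such that $s_E(\hat y)\ne0$ for every component $E$ of $R$. Let $D$ be a reduced divisor with $s_E(\hat y)=0$ for every component $E$. Then the number of components of $D$ is $\lesssim\mu(D)(1+\mu(N))$.*

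Consider the subspace of $N^1(X)$ spanned by the prime divisors whose equations do not vanish at $\hat y$. Let $r$ be its codimension. Choose finitely many such prime divisors $R_i$ that span it and include the components of $R$. Choose very ample classes $L_1,\dots,L_r$ that, together with the $R_i$, span $N^1(X)$. Let $\Sigma$ contain $D$, $\operatorname{Supp}N$ and the $R_i$.

**Lemma 6.2.** *Given finitely many proper subspaces of $\mathbb R^r$, there is a degeneration such that:*

1. *$p_{R_i}(0,0)\neq0$ for all $i$;*
2. *$p_E(0,0)=0$ for every component $E$ of $D$;*
3. *the vector $(L_1\cdot w,\dots,L_r\cdot w)$ lies in none of the given subspaces.*

*Proof.* **Step 1: a klt singularity.** Let $T_1\subset T$ be the common kernel of the characters $L_i$. Put $T_0=T/T_1=\mathbb G_m^r$ and $X^\natural=\hat X^\circ/T_1$, a $T_0$-torsor over $X$.

On the affine open set $\{\prod s_{R_i}\ne0\}\subset\hat X$, the group $T_1$ acts with finite stabilizers, and freely in codimension one. The quotient $V$ is therefore klt. It contains
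$$V^\circ=X^\natural|_{X\setminus\bigcup R_i}$$
as a smooth open subset whose complement has codimension at least $2$.

Let $y\in V$ be the image of $\hat y$. By the choice of the $R_i$, every function of nonzero $T_0$-weight vanishes at $y$. So $y$ is fixed by $T_0$.

Sections of $L_i$ are functions on $V$ whose weight is the $i$-th basis vector. For each component $E$ of $D$, some power of $s_E$ times a Laurent monomial in the $s_{R_i}$ is a $T_0$-homogeneous function on $V$ vanishing at $y$.

Take $v,\mathcal V,V_0$ from (Q4). Let $\mathcal V'\subset\mathcal V$ be the complement of $\operatorname{Sing}V_0$ and of the closure of $(V\setminus V^\circ)\times\mathbb G_m$. Then $z:\mathcal V'\to\mathbb A^1$ is smooth. The complement of $V_0'=V_0\cap\mathcal V'$ in $V_0$ has codimension at least $2$.

**Step 2: a homogeneous curve.** For $(\xi,b)\in\mathbb Z^r\times\mathbb Z_{>0}$, define a $\mathbb G_m$-action on $\mathcal V$ by giving $\varphi z^{-j}$ the weight $\xi\cdot\chi+bj$, where $\chi$ is the $T_0$-weight of $\varphi$. In particular $z$ has weight $-b$. By finite generation, this makes $V_0$ a positively graded cone for all $(\xi,b)$ in an open cone around $(0,1)$.

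Let $v_i$ be the minimum of $v$ on $H^0(X,L_i)\setminus0$. Choose $(\xi,b)$ in this open cone so that $(\xi_i+bv_i)_i$ avoids the given subspaces.

Give $\mathbb A^2$ the weights $(1,1)$. The action on the klt cone $V_0\times\mathbb A^2$ is free in codimension one, so its projectivization $Q$ is a klt Fano variety. By (Q3), $Q$ has a free rational curve inside the free quotient $(V_0'\times(\mathbb A^2\setminus0))/\mathbb G_m$. Lifting this curve and projecting to $V_0'$ gives a morphism
$$\eta:\mathbb A^2\setminus0\to V_0',\qquad\eta(\lambda p)=\lambda^m\cdot\eta(p),\quad m>0 .$$
We may assume that the image of $\eta(0,1)$ in the projectivization of $V_0$ is general.

The bundle on $\mathbb P^1$ descended from $\eta^*T_{V_0}$ is nef. Indeed, it is a quotient of an extension of $T_Q|_{\mathbb P^1}$ by $\mathcal O$.

**Step 3: gluing to a based map.** Let $\mathcal C$ be the blow-up of $\mathbb P^1_t\times\mathbb A^1_\varepsilon$ at $(0,0)$. Its central fibre is $C_0\cup C_1$, with $C_1$ exceptional. Away from $t=\infty$,
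$$\mathcal C=((\mathbb A^2\setminus0)\times\mathbb A^1)/\mathbb G_m ,$$
with coordinates $(t',\varepsilon',u)$ of weights $(1,1,-1)$, where $t=ut'$ and $\varepsilon=u\varepsilon'$. Put
$$\mathcal Y_1=\{(p,t',\varepsilon',u):p\in\mathcal V',\ z(p)=u^{mb}\}/\mathbb G_m,$$
where $\lambda$ acts on $p$ through $\lambda^m$. This scheme is smooth over $\mathcal C$ and carries a $T_0$-action. Setting $u=1$ identifies it, away from $C_1$, with $V^\circ\times(\mathbb A^2\setminus0)$. The map $\eta$ is a section over $C_1$.

By smoothness there is a formal section along $C_0$ at the node that meets $\eta$ there. It is a point of $V^\circ(\mathbb C((t)))$ and determines an arc in $X$. For some $c\geq 0$, the image of the relative tangent bundle of $\mathcal Y_1$ in $T_X$ along this arc contains $t^cT_X$.

Call a point of $V^\circ(\mathbb C((t)))$ *good* if it extends to a formal section meeting $\eta$ and has this last property, with the same $c$. All points $t$-adically close to the chosen one are good. So are their translates by elements of $T_0(\mathbb C[[t]])$ congruent to $1$.

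The smooth map $V^\circ\to X$ is $t$-adically open. By (Q2), there is thus a based map $f_0$ with $H^1(f_0^*T_X(-c-1))=0$ whose arc at $0$ has a good lift. The torsor $f_0^*X^\natural$ is trivial over $\mathbb A^1$. Multiplying a trivialization by a constant and a cocharacter gives a lift of $f_0$ over $\mathbb A^1\setminus0$ whose germ at $0$ is good.

Twist $X^\natural\times\mathbb P^1$ by a $T_0$-torsor on $\mathbb P^1$, trivial over $\mathbb A^1$, so that this lift extends over $\infty$. Let $\mathcal Y_2$ be the pullback of the twisted bundle to $\mathcal C\setminus C_1$. Glue $\mathcal Y_1$ and $\mathcal Y_2$ along $V^\circ\times(\mathbb A^2\setminus0)$. We obtain a smooth separated scheme $\mathcal Y\to\mathcal C$ with a section over $C_0\cup C_1$.

Let $\mathcal N$ be the sheaf of vertical tangent vectors along this section whose image in $T_X$ vanishes at $\infty$.

* On $C_1$ it is nef, by Step 2. So $H^1(C_1,\mathcal N(-\text{node}))=0$.
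* On $C_0$, its image in $f_0^*T_X\otimes\mathbb C(t)$ contains $f_0^*T_X(-c[0]-[\infty])$ with finite colength. The kernel contains, with finite colength, the sheaf $\mathcal O^r$ coming from the $T_0$-action. So $H^1(C_0,\mathcal N)=0$.

Hence $H^1(C_0\cup C_1,\mathcal N)=0$. The section therefore extends over an étale neighbourhood $B$ of $\varepsilon=0$, with $\infty$ still mapping to $x$. Projecting to $X$ gives a degeneration $f_\varepsilon$ that is regular away from $(0,0)$.

**Step 4: the three properties.** Near $C_1$ the section lies in $\mathcal Y_1$. So a punctured neighbourhood of $(0,0)$ maps to $V^\circ$, which proves property 1.

Let $\varphi$ be a function on $V$ of $T_0$-weight $\chi$. On $\mathcal Y_1$,
$$\varphi=u^{m(\xi\cdot\chi+bv(\varphi))}\cdot(\varphi z^{-v(\varphi)})(p).$$
The second factor is regular, and along $\eta$ it is the initial form of $\varphi$. If $\varphi(y)=0$, the exponent of $u$ is positive. For the functions attached in Step 1 to the components $E$ of $D$, the pullback of $\varphi$ is a unit times a power of $p_E$. This proves property 2.

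Finally, let $\varphi$ be a general section of $L_i$, with divisor $G_i$. Then $v(\varphi)=v_i$, and its initial form is nonzero at $\eta(0,1)$. Also $G_i$ misses the limit of $f_\varepsilon(0)$. Formula (2) gives $L_i\cdot w=m(\xi_i+bv_i)$, which proves property 3. ∎

*Proof of Proposition 6.1.* Curves of $H$-degree at most $n+r$ have finitely many numerical classes. Apply Lemma 6.2 to the proper subspaces of $\mathbb R^r$ spanned by their vectors $(L_i\cdot\Gamma)_i$, including the zero subspace if $r>0$. Let $f_\varepsilon\in M_d$ be the resulting degeneration, and choose general $G_i\in|L_i|$.

In $M_d\times(B\setminus0)$, impose on $(f,\varepsilon)$ the conditions
$$f(0)=f_\varepsilon(0),\qquad p^f_{G_i}(0)=p^{f_\varepsilon}_{G_i}(0)\quad(1\le i\le r).$$
A component $W$ containing the curve $(f_\varepsilon,\varepsilon)$ has dimension at least $d+1-n-r$. Adjoin the coefficients of the $p_{R_i}$ as extra affine coordinates, and take the closure of $W$ over $Z_d\times B$.

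In its fibre over $0\in B$, the open set where all $p_{R_i}(0)\ne0$ is nonempty, by property 1. It has dimension at least $d-n-r$. It maps to $Z_d$ with finite fibres, because each root of a limit of $p_{R_i}$ is a root of $h$ or a point of $g^*R_i$. By Lemma 3.1 it contains a point with
$$e+\ell\le n+r .$$

Approach this point by a curve in $W$, ramified to order $k$ over $0\in B$. Let $\sigma',w',g'$ be the data of this new degeneration. Formula (2) shows that $w'$ and $kw$ have the same intersections with all $R_i$ and $G_i$. Hence $w'=kw$.

By (3) and property 3, the curves occurring in $w'$ span $\mathbb R^r$. Therefore $e\ge r$, and so
$$\ell\le n .$$
Formula (1) gives $R\cdot\sigma'\le0$ and $N\cdot\sigma'\ge-\operatorname{ord}_0g'^*N$. By (4),
$$e=(R-N)\cdot\sigma'\le n\operatorname{Arn}(N)\lesssim\mu(N).$$
Since $w'=kw$, formula (2) shows that property 2 also holds for the new degeneration. By (1) and (4), the number of components of $D$ is at most
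$$D\cdot\sigma'+\operatorname{Arn}(D)\ell\lesssim\mu(D)(e+n).\qquad∎$$

## 7. The effective cone is nearly symmetric

**Proposition 7.1.** *A reduced divisor $D$ with $\mu(D)\lesssim1$ has $\lesssim1$ components.*

*Proof.* Write $D=D_1+\dots+D_k$. By Proposition 5.2, each vertex of $\Pi$ is positive on at most $m$ of the $D_l$, for some $1\le m\lesssim1$. Put $c=9mn$. Let $q\lesssim1$ be the bound in Proposition 6.1 for reduced subdivisors of $D$ when $\mu(N)\le c$.

Maximize $A=\sum a_l$ subject to $a_l\ge0$ and $H-\sum a_lD_l\in\operatorname{Eff}$. Choose a rational optimum and an effective $\mathbb Q$-divisor $\Theta\equiv H-\sum a_lD_l$. We have $A\ge k/\mu(D)$ and $a_l\le\Lambda$. It suffices to show that $A\lesssim1$.

Linear programming duality gives $\gamma_*\in\Pi$ with
$$\Theta\cdot\gamma_*=0,\qquad a_lD_l\cdot\gamma_*=a_l/A .$$
Discard the indices with $a_l=0$. For a set $S$ of indices, put
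$$L_S=H+c\Bigl(\Theta+\sum_{l\in S}a_lD_l\Bigr).$$
Then $H^n\le\operatorname{vol}(L_S)\le(1+c)^nH^n$. Choose $S$ maximizing $2^{-|S|/(q+1)}\operatorname{vol}(L_S)$. It satisfies
$$|S|\le(q+1)n\log_2(1+c)\lesssim1 .$$
We assume $A>c\Lambda|S|$ and derive a contradiction.

*A divisor along which $L_S$ is thin.* Write $\gamma_*$ as a convex combination of vertices. One of them, $\gamma$, satisfies
$$\Theta\cdot\gamma=0,\qquad\sum_{l\in S}a_lD_l\cdot\gamma<1/c .$$
Thus $L_S\cdot\gamma\le2$. Since $\sum_l a_lD_l\cdot\gamma=1$ has at most $m$ nonzero terms, some $j\notin S$ has $a_jD_j\cdot\gamma\ge1/(2m)$. Consequently
$$\operatorname{ord}_{D_j}E\le4ma_j\quad\text{for every effective }E\equiv L_S.\tag{7}$$

*Making many divisors meet.* For $\theta_l\in[0,1]$, with $l\notin S\cup\{j\}$, consider
$$L=L_S+ca_jD_j+c\sum_l\theta_la_lD_l .$$
Require that $L$ have an effective representative not containing $D_j$. This is a rational polyhedral condition, because $\operatorname{Cox}(X)/(s_{D_j})$ is a finitely generated graded domain. It holds when all $\theta_l=1$, since then $L\equiv(1+c)H$. Choose a rational solution minimizing $\sum\theta_l$, and put $J=\{l:\theta_l>0\}$.

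For $l\in J$, minimality says that every section of a multiple of $L$ divisible by $s_{D_l}$ is also divisible by $s_{D_j}$. In the GIT quotient $\hat X^{ss}(L)/\!/T$, the image of $\{s_{D_l}=0\}$ therefore contains the image of $\{s_{D_j}=0\}$. The latter image is nonempty.

Take $\hat y$ in the closed orbit over one of its points. Then $s_{D_l}(\hat y)=0$ for all $l\in J$, while some section of a multiple of $L$ is nonzero at $\hat y$. Moreover $N=L-H$ is effective and $\mu(N)\le c$. Proposition 6.1 gives $|J|\le q$. By the choice of $S$,
$$\operatorname{vol}(L)\le\operatorname{vol}(L_{S\cup J\cup\{j\}})\le2\operatorname{vol}(L_S).\tag{8}$$

*The contradiction.* Form Okounkov bodies for a flag beginning with $D_j$, so that the first coordinate $x_1$ is $\operatorname{ord}_{D_j}$. The body of $L$ meets $\{x_1=0\}$. By (7), it contains a translate of the body of $L_S$ inside the slab
$$ca_j\le x_1\le(c+4m)a_j .$$
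Its width in the direction $x_1$ is thus at least $ca_j$, and by (8) the slab contains at least half of its volume.

If a convex body in $\mathbb R^n$ has volume $\mathsf V$ and width $\tau$ in the direction $x_1$, every slice $\{x_1=\text{const}\}$ has volume at most $n\mathsf V/\tau$. Hence $1/2\le4mn/c=4/9$, a contradiction. ∎

Put $\gamma_H=H^{n-1}/H^n\in\Pi$.

**Lemma 7.2.** *Every prime divisor $D$ satisfies $\mu(D)\le n\,D\cdot\gamma_H+n^2$.*

*Proof.* Let $\tilde D$ be a resolution of $D$. By Kawamata–Viehweg vanishing, $h^0(K_{\tilde D}+jH)$ is given for $j\ge1$ by a polynomial of degree $n-1$. It is therefore nonzero for some $1\le j\le n$.

A nonzero section gives a section of $\omega_D(jH)$. This lifts to $X$, since $H^1(K_X+jH)=0$. Hence $M=D+(j-1)H$ has a representative not containing $D$, and so $M$ is movable.

We now use the argument for Siu's inequality. Choose $G,G'\in|kM|$ without common components. Multiplication by powers of $s_{G'}$ shows that $h^0(G,aH-iG)\le h^0(G,aH)$ for $i\geq 0$. Thus
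$$h^0(aH-bG)\ge h^0(aH)-b\,h^0(G,aH).$$
It follows that $H-sM$ is big for $s<1/(nM\cdot\gamma_H)$. So $\mu(D)\le\mu(M)\le nM\cdot\gamma_H$. ∎

**Proposition 7.3.** *There is $\gamma_0\in\Pi$ such that $\mu(D)\lesssim D\cdot\gamma_0$ for every $D\in\operatorname{Eff}$.*

*Proof.* Let $D_l$ be finitely many distinct prime divisors generating $\operatorname{Eff}$. By the minimax theorem and the subadditivity of $\mu$, it suffices to prove that, for rational $a_l\ge0$,
$$\mu\Bigl(\sum a_lD_l\Bigr)=1\quad\Longrightarrow\quad\sum a_l\mu(D_l)\lesssim1 .$$
If $\mu(D_l)>2n^2$, Lemma 7.2 gives $\mu(D_l)\le2nD_l\cdot\gamma_H$. These terms contribute at most $2n$. It remains to bound $\sum a_l$ over the indices with $\mu(D_l)\le2n^2$.

Select each such $D_l$ independently with probability $a_l/\Lambda\le1$, and let $D$ be the sum of those selected. Since $e^s\le1+2s$ on $[0,1]$, every $\gamma\in\Pi$ satisfies
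$$\mathbb E\exp\bigl(D\cdot\gamma/(2n^2)\bigr)\le e .$$
For each $U\in\mathcal U$ meeting $\Pi$, let $\gamma_U$ be the barycentre of $\Pi\cap U$. With probability at least $3/4$,
$$D\cdot\gamma_U\le2n^2(\log|\mathcal U|+3)\quad\text{for all such }U .$$
A nonnegative affine function on a convex body of dimension $k$ is at most $k+1$ times its value at the barycentre. By (6), on this event $\mu(D)\lesssim1$.

By Proposition 7.1, the number of selected divisors is then $\lesssim1$ with probability at least $3/4$. Its variance is at most its mean. Chebyshev's inequality shows that the mean $\sum a_l/\Lambda$ is $\lesssim1$. ∎

## 8. Proof of Theorem 1

Write $\rho=\rho(X)$ and $\mathcal K=\{D\in\operatorname{Eff}:D\cdot\gamma_0=1\}$.

**Lemma 8.1.** *To each $U\in\mathcal U$ and each linear form on $U$ one can assign a list of at most $\rho+n$ points of $\mathcal K$, with the following property. Every $D\in\operatorname{Eff}$ is, for some $U$, a nonnegative combination of the list assigned to $(U,D|_U)$.*

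*Proof.* Order the vertices of $\Pi$. For each face $\mathcal F$ of $\operatorname{Eff}$ with $\mathcal F\cap\operatorname{Mov}\ne0$, fix a rational class $M(\mathcal F)$ in the relative interior of $\mathcal F\cap\operatorname{Mov}$.

Start with $D$ and $\mathcal F=\operatorname{Eff}$. Subtract from $D$ the largest multiple of $M(\mathcal F)$ that leaves it effective. Let $\gamma$ be the first vertex that vanishes on the remainder and is positive on $M(\mathcal F)$. Replace $D$ by the remainder and $\mathcal F$ by $\mathcal F\cap\gamma^\perp$. Repeat until $\mathcal F\cap\operatorname{Mov}=0$.

We claim that there are at most $n$ steps. For a movable class $M$, let $\mathbb C(M)\subset\mathbb C(X)$ be the field of ratios of sections of its multiples. This is the function field of the base of its Iitaka fibration, and it is algebraically closed in $\mathbb C(X)$.

For successive classes $M,M'$, the class $M-sM'$ is effective for small $s>0$. So $\mathbb C(M')\subset\mathbb C(M)$. Suppose the fields were equal. Choose nonzero sections $s_0,\dots,s_k$ of a multiple of $M$ with no common factor. Write $s_i/s_0=s_i'/s_0'$, using sections of a multiple of $M'$. Then $s_0$ divides $s_0'$. This contradicts $M'\cdot\gamma=0<M\cdot\gamma$. Thus the transcendence degree drops at each step, which proves the claim.

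The prime divisors in the final face are linearly independent, since a relation among them would give a nonzero movable class in that face. Take these divisors and the classes $M(\mathcal F)$ used along the way, normalized to lie in $\mathcal K$. They form a list of length at most $\rho+n$ whose cone contains the original $D$.

For a given $U$, run the same procedure using only the inequalities from vertices lying in $U$. If it cannot continue, assign the empty list. The outcome depends only on $D|_U$. It agrees with the original outcome whenever $U$ contains the vertices chosen originally, and such a $U$ exists by (6). ∎

Put $\|D\|=\max_{\gamma\in\Pi}|D\cdot\gamma|$. By John's theorem, $N^1(X)$ has a Euclidean norm with
$$\|D\|\le|D|\le\sqrt\rho\,\|D\| .$$
By Proposition 7.3,
$$|E|\lesssim\sqrt\rho\quad\text{for all }E\in\mathcal K\cup\{H\}.\tag{9}$$
We may assume $\rho\ge2n(n+1)$.

Let $G$ be a standard Gaussian vector in $N^1(X)$. For $U\in\mathcal U$, write $G=G_U+G_U'$, where $G_U'$ is the orthogonal projection onto the annihilator of $U$. The two summands are independent, and $G_U$ lies in a space of dimension at most $n(n+1)$.

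For $\gamma\in\Pi\cap U$ we have $|G\cdot\gamma|\le|G_U|$. By (6) and Gaussian tail bounds, there is $\tau\lesssim1$ such that $\|G\|\le\tau$ with probability at least $1/2$. On this event, $D=\tau H+G$ is effective and $D\cdot\gamma_0\le2\tau$.

For each $U$, let $\mathcal L_U$ consist of $H$ and the list assigned to $(U,D|_U)$. It depends only on $G_U$. By Lemma 8.1, whenever $\|G\|\le\tau$ there is a $U$ for which
$$|G_U'|^2=\langle D-\tau H,G_U'\rangle\le3\tau\max_{E\in\mathcal L_U}|\langle E,G_U'\rangle|.\tag{10}$$

Now fix $U$ and condition on $G_U$, so that $\mathcal L_U$ is fixed. The vector $G_U'$ is Gaussian in dimension at least $\rho/2$. Hence $|G_U'|^2\le\rho/4$ has probability at most $e^{-\rho/32}$. By (9), for each $E\in\mathcal L_U$,
$$\Pr\bigl(|\langle E,G_U'\rangle|\ge\rho/(12\tau)\bigr)\le2\exp(-\rho/\Lambda^{C'})$$
with $C'$ absolute. Summing the probability of (10) over $U$ gives
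$$\frac12\le|\mathcal U|\Bigl(e^{-\rho/32}+2(\rho+n+1)e^{-\rho/\Lambda^{C'}}\Bigr).$$
Since $\log|\mathcal U|\lesssim1$, this implies $\rho\lesssim1+\log\rho$. Hence $\rho\lesssim1$, which is Theorem 1. ∎
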